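\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\BR}{\mathbb R}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\CD}{\mathcal D}
\newcommand{\CG}{\mathcal G}
\newcommand{\CP}{\mathcal P}
\newcommand{\CW}{\mathcal W}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\inte}{int}

\title{Meridians, limit sets, and Hausdorff dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the limit set of a handlebody of genus $g\geq 2$, the closure of its meridians in the $(6g-7)$-dimensional sphere of projective measured laminations, has Hausdorff dimension strictly between $6g-8$ and $6g-7$. The upper bound sharpens Kerckhoff's theorem that the limit set has measure zero. The lower bound says that the minimal filling limits of meridians have larger dimension than all the other limits together. We also show that the number of meridians of length at most $L$ lies between $L^{6g-8+c}$ and $L^{6g-6-c}$ for some $c>0$.
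\end{abstract}

\maketitle

\section{Introduction}

Fix a handlebody\footnote{The results also hold for many other $3$-manifolds with compressible boundary, see Remark \ref{general}.} $H$ of genus $g\geq 2$, with boundary $S$. The \emph{meridians} of $H$ are the essential simple closed curves on $S$ that bound discs in $H$. Regard them as points of Thurston's sphere $\PML(S)$, which has dimension $6g-7$. Their closure
$$\Lambda \subset \PML(S)$$
is the \emph{limit set} of $H$. This paper is about how large $\Lambda$ is.

\subsection{The size of the limit set}
Masur \cite{Masur} introduced $\Lambda$ as the limit set of the group of mapping classes that extend over $H$, and showed that it is nowhere dense. Kerckhoff \cite{Kerckhoff} proved that it has measure zero; a gap in the argument was repaired by Gadre \cite{GadreLimit}. The limit set is used to define the Masur domain, which governs degenerations of hyperbolic structures on $H$, see \cite{Lecuire}. By work of Biringer-Johnson-Minsky \cite{BJM}, it also detects the pseudo-Anosov maps that have a power extending over a nontrivial compression body in $H$. To our knowledge, no finer estimate of its size than Kerckhoff's has appeared.

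Biringer-Lecuire \cite{BL} characterize the Hausdorff limits of meridians, up to isolated leaves, in terms of their minimal components. This reduces the description of limits of meridians to the minimal filling ones, for which, as they point out, there may be no simple criterion.

Now, the laminations that are not minimal and filling lie in countably many polyhedra of dimension $6g-8$, one for each simple closed curve that they might miss. Band sums and twists show that $\Lambda$ contains the whole polyhedron of any nonseparating meridian, compare \cite{Lecuire} and \cite[\S 7]{BL}. So the dimension of $\Lambda$ is at least $6g-8$ and at most $6g-7$. Both values are plausible, but neither is correct.

\begin{theorem}[The limit set is a fractal, see Theorems \ref{upper} and \ref{lower}]\label{main}
For every $g\geq 2$, the Hausdorff and upper Minkowski dimensions of the limit set satisfy
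$$6g-8 \ <\ \dim_H \Lambda \ \leq\ \overline{\dim}_M\, \Lambda \ <\ 6g-7.$$
\end{theorem}

So the case left open in \cite{BL} accounts for the bulk of the limit set, and it has no description by smooth or piecewise linear families.

\begin{corollary}\label{filling}
The set of minimal filling laminations in $\Lambda$ has strictly larger Hausdorff dimension than its complement in $\Lambda$. Neither this set nor $\Lambda$ is a countable union of Lipschitz submanifolds of $\PML(S)$.
\end{corollary}

\subsection{Counting meridians}
Give $S$ a hyperbolic metric. By Mirzakhani \cite{Mirzakhani}, the number of simple closed geodesics of length at most $L$ grows like $L^{6g-6}$. The most obvious infinite families of meridians, the band sums of a fixed one, grow like $L^{6g-8}$. Again the truth is strictly in between.

\begin{theorem}[Counting meridians, see Theorems \ref{upper} and \ref{lower}]\label{count}
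There is $c=c(g)>0$ such that for all large $L$,
$$L^{6g-8+c}\ \leq\ \#\{\text{meridians of length at most } L\}\ \leq\ L^{6g-6-c}.$$
\end{theorem}

We do not determine the dimension or the growth exponent exactly, and our constants are not explicit.

\subsection{Where the extra dimension comes from}
The upper bounds are assembled from known tools, chiefly theorems of Maher-Schleimer \cite{MS} and Yang \cite{Yang}. They are analogous to the bound of Avila-Hubert-Skripchenko \cite{AHS} for the Rauzy gasket. The lower bounds are the main work.

Their model is Beardon's theorem \cite{Beardon} that a nonelementary Kleinian group with a rank $k$ cusp has critical exponent strictly greater than $k/2$. Our `cusp' is the stabilizer of two disjoint meridians $m_1,m_2$. It does not extend over $H$, but it does extend over the compression body obtained by compressing $m_1,m_2$, and that is enough. A long excursion into this cusp twists around both curves while moving freely in their complement. At every length scale, these excursions are just numerous enough to produce a set of codimension one. Allowing many scales at once gives strictly more.

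The obstacle is that mapping classes act on $\PML(S)$ in a very nonconformal way, so counting pieces does not by itself bound dimension from below. An excursion does not contract at all in two directions, and it contracts most strongly in three others. We remove the first problem by cutting $\ML(S)$ into affine slices of codimension three, and choosing the twisting numbers so that every slice in a fixed family is hit. This is reminiscent of the blenders of Bonatti-D\'iaz \cite{BD}. The slices are coisotropic for Thurston's symplectic form, and their null foliations are exactly the strongly contracted directions. Along these foliations the dynamics is nearly conformal, and counting does work.

\subsection{Outline of the paper}
Section \ref{prelims} collects the results that we quote, and \S \ref{uppersec} proves the upper bounds. In \S \ref{tracksec} we state the lower bounds for a general class of subgroups of the mapping class group, and construct the excursions. The dimension estimate is in \S \ref{slicesec}, and in \S \ref{meridiansec} we apply it to handlebodies.

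\section{Preliminaries}\label{prelims}

Throughout, $h:=6g-6$. We write $x\lesssim y$ if $x\leq Cy$ for a constant $C$, and $x\asymp y$ if also $y\lesssim x$.

\subsection{Measured laminations}
See \cite{PH} for train tracks and measured laminations. Train track charts give $\ML(S)$ a piecewise linear structure of dimension $h$, a $\Mod(S)$-invariant Lebesgue measure, and a homogeneous metric that is well defined up to bilipschitz equivalence. Dimensions are computed in this metric. Let $\hat\Lambda\subset\ML(S)$ be the cone over $\Lambda$.

Fix a finite filling collection of curves $\sigma$, and set $\|\lambda\|:=i(\lambda,\sigma)$. This is comparable to hyperbolic length, and to any norm in a chart. By Luo-Stong \cite{LS}, for every curve $x$ we have
\begin{equation}\label{lipschitz}
|i(\lambda,x)-i(\lambda',x)|\lesssim \|x\|\dist(\lambda,\lambda').
\end{equation}
Fix a point $o$ in Teichm\"uller space, and for $f\in\Mod(S)$ let $|f|$ be the Teichm\"uller distance from $o$ to $fo$. Kerckhoff's distance formula gives $e^{|f|}\asymp\|f\sigma\|$.

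\subsection{The disc set and the Teichm\"uller flow}
Let $\CD$ be the set of meridians, regarded as a subset of the curve graph $\mathcal C(S)$.

\begin{fact}\label{curvefact}
\begin{enumerate}
\item \emph{(Masur-Minsky \cite{MM1,MM2})} The graph $\mathcal C(S)$ is hyperbolic and $\CD$ is quasiconvex. The systole map from Teichm\"uller space to $\mathcal C(S)$ is coarsely Lipschitz, and takes geodesics to uniform unparametrized quasigeodesics.
\item \emph{(Bowditch \cite{Bowditch})} For every $K$ there is $R$ such that if $a,b,x$ are curves with $i(a,b)>0$ and $i(a,x)\,i(x,b)\leq K\, i(a,b)$, then $x$ lies within $R$ of a geodesic from $a$ to $b$.
\item \emph{(Maher-Schleimer \cite{MS})} For every $R$ there is $b\in\Mod(S)$ such that no translate of $\CD$ comes within $R$ of both $\sigma$ and $b\sigma$.
\end{enumerate}
\end{fact}

Here, (2) combines Bowditch's bound on the diameter of the set of curves that are short in a singular flat metric with his description of geodesics by such curves. Part (3) holds because $\mathcal C(S)$ still has infinite diameter after all disc sets are coned off.

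\begin{fact}\label{flowfact}
\begin{enumerate}
\item \emph{(Yang \cite[Theorem C]{Yang})} There is $\epsilon>0$ as follows. Given $b\in\Mod(S)$, call $f$ \emph{barrier-free} if no translate of the pair $\{o,bo\}$ lies in the $\epsilon$-neighborhood of the geodesic $[o,fo]$. Then for some $c>0$, the number of barrier-free $f$ with $|f|\leq T$ is $\lesssim e^{(h-c)T}$.
\item \emph{(Athreya \cite{Athreya}, Avila-Resende \cite{AR})} There are $c>0$ and a compact subset of moduli space such that the unit area quadratic differentials whose orbits avoid it for time $[0,T]$ have Masur-Veech measure $\lesssim e^{-cT}$.
\end{enumerate}
\end{fact}

Yang's theorem applies because the action on Teichm\"uller space is statistically convex cocompact \cite{EMR,ACT}, and has growth rate $h$ \cite{ABEM}.

\subsection{Rauzy induction}\label{rauzysec}
Let $\Sigma$ be a connected punctured surface with $d:=\dim\ML(\Sigma)>0$. Rauzy induction for the principal stratum of $\Sigma$, with the punctures labeled, is a rule for splitting maximal train tracks. It prescribes the place to split, and leaves only the choice of left or right. So, given two such splitting sequences that start at the same track, either one extends the other or they \emph{diverge} at some split.

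A \emph{loop} is such a sequence that runs from a base track $\tau_0$ to $p(\tau_0)$, where $p$ is a pure mapping class. We denote the loop by $p$ too. Loops can be concatenated. Write $B_p$ for the incidence matrix of $p$, and $V_0$ for the cone of measures on $\tau_0$.

\begin{fact}[see \cite{BoL,GadreNC,AR}]\label{rauzy}
One can choose $\tau_0$ and a loop $\varphi$ such that:
\begin{enumerate}
\item $B_\varphi$ is positive, the splitting sequence moves every cusp, and $\varphi$ is pseudo-Anosov. The complementary regions of its attracting lamination are trigons and once-punctured monogons, like those of $\tau_0$.
\item The first return of Rauzy induction to $U:=\varphi(V_0)$ is defined almost everywhere. Its inverse branches are loops $e$ that begin with $\varphi$, which we call \emph{letters}, and the cones $e(U)$ tile $U$ up to measure zero.
\item $\sum_e \|B_e\|^{-d}\log\|B_e\|<\infty$.
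\end{enumerate}
\end{fact}

This is the usual Markov coding of the Teichm\"uller flow, and (3) expresses the finiteness of the Masur-Veech volume.

We will use three elementary properties of products of nonnegative integer matrices. Suppose that a splitting sequence contains $i\geq1$ disjoint copies of $\varphi$. Then all entries of its matrix are at least $2^{i-1}$. By Birkhoff's contraction theorem, the directions of its columns are exponentially close in $i$. Finally, $\|B_{pp'}\|\asymp\|B_p\|\,\|B_{p'}\|$ whenever $p'$ begins with $\varphi$.

\begin{lemma}\label{words}
There is $b_0$ such that for every $l\geq1$, the finite set $\CW_l$ of $l$-letter words $w$ with $\|B_w\|\leq e^{b_0l}$ satisfies
$$\sum_{w\in\CW_l}\|B_w\|^{-d}\geq 1/b_0.$$
\end{lemma}

\begin{proof}
Loops preserve volume, and $\|wx\|\asymp\|B_w\|\,\|x\|$ for $x\in U$. So, a random point of the unit ball of $U$ lies in $w(U)$ with probability $\asymp\|B_w\|^{-d}$. It follows that the $i$th letter of a random point is $e$ with probability $\lesssim\|B_e\|^{-d}$, uniformly in $i$. By Fact \ref{rauzy} (3), the mean of $\log\|B_w\|$ over $l$-letter words is $\lesssim l$. Now use Markov's inequality.
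\end{proof}

\section{Upper bounds}\label{uppersec}

Let $\CG_R$ be the set of $f\in\Mod(S)$ such that some component of $f\sigma$ is within $R$ of $\CD$ in the curve graph.

\begin{lemma}\label{sparse}
For every $R$ there is $c>0$ such that
$$\#\{f\in\CG_R : |f|\leq T\}\lesssim e^{(h-c)T}.$$
\end{lemma}

\begin{proof}
If $f\in\CG_R$, Fact \ref{curvefact} (1) implies that the systoles along $[o,fo]$ stay a bounded distance from $\CD$. So with $\epsilon$ as in Fact \ref{flowfact} (1), there is $R'=R'(R,\epsilon)$ such that $f'\sigma$ is within $R'$ of $\CD$ whenever $f'o$ is within $\epsilon$ of $[o,fo]$. Apply Fact \ref{curvefact} (3) to $R'$. For the resulting $b$, every element of $\CG_R$ is barrier-free.
\end{proof}

\begin{theorem}[Upper bounds]\label{upper}
There is $c>0$ such that $\overline{\dim}_M\,\Lambda\leq h-1-c$, and the number of meridians $m$ with $\|m\|\leq L$ is $\lesssim L^{h-c}$.
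\end{theorem}

\begin{proof}
We start with the count. Let $m$ be a geodesic meridian in a fixed hyperbolic metric. The arcs dual to the cut locus of $m$ are disjoint, bounded in number and length, and cut $S\setminus m$ into discs. Together with $m$, they form a filling graph of length $\lesssim\|m\|$. Up to homeomorphism there are finitely many such graphs, so there is some $f$ that takes one of finitely many model graphs to this one. Then $m$ is the image of one of finitely many curves under $f$, and $\|f\sigma\|\lesssim\|m\|$. Also, $f\in\CG_R$ for a uniform $R$. So the count follows from Lemma \ref{sparse}.

For the dimension bound, it suffices to show that the volume of
$$E_T:=\{\lambda\in\ML(S) : 1\leq\|\lambda\|\leq2,\ \dist(\lambda,\hat\Lambda)\leq e^{-2T}\}$$
decays exponentially in $T$. Cover $\{1\leq\|\lambda\|\leq2\}$ by finitely many compact sets $X$, each small enough that there is a closed ball $X'\subset\PML(S)$ for which all pairs in $X\times X'$ fill $S$. Such a pair $(\lambda,[\lambda'])$ determines a unit area quadratic differential with vertical lamination $\lambda$. These differentials form a compact set, on which the Masur-Veech measure is comparable to the product measure.

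By Fact \ref{flowfact} (2) and invariance of the measure, the pairs whose orbits avoid a fixed compact part of moduli space during $[T/2,T]$ have exponentially small measure. Take any other pair, with $\lambda\in E_T$. At some time $t\in[T/2,T]$, its orbit is a bounded distance from a point $fo$. The curves $f\sigma$ have bounded flat length at that time, so
$$|f|=t+O(1),\qquad \|f\sigma\|\asymp e^t,\qquad i(\lambda,f\sigma)\lesssim e^{-t}.$$
By \eqref{lipschitz}, the last inequality persists within distance $2e^{-2T}$ of $\lambda$. Hence, there is a meridian $m$ with $i(m,f\sigma)\lesssim e^{-t}\|m\|$. Pick a component $a$ of $\sigma$ with $i(a,m)\asymp\|m\|$, and any component $x$ of $f\sigma$. Then
$$i(a,x)\,i(x,m)\lesssim e^t\cdot e^{-t}\|m\|\asymp i(a,m).$$
By Fact \ref{curvefact} (1) and (2), we have $f\in\CG_R$ for a uniform $R$.

The set of $\lambda$ with $i(\lambda,f\sigma)\lesssim e^{-|f|}$ is the image under $f$ of a ball of radius $\lesssim e^{-|f|}$, so it has volume $\lesssim e^{-h|f|}$. The remaining pairs therefore have measure at most a constant times
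$$\sum_{f\in\CG_R,\ |f|\geq T/2-O(1)}e^{-h|f|},$$
which is exponentially small by Lemma \ref{sparse}.
\end{proof}

\section{Excursions around two curves}\label{tracksec}

In this section and the next, we forget the handlebody and prove the following analogue of Beardon's theorem.

\begin{theorem}[Lower bounds]\label{lower}
Let $m_1,m_2$ be disjoint curves on $S$ whose complement $\Sigma$ is connected, and let $m_3$ be an essential nonperipheral curve in $\Sigma$. Suppose that a subgroup $G<\Mod(S)$ contains
\begin{enumerate}
\item all mapping classes supported in $\Sigma$, including the Dehn twists around $m_1,m_2$, and
\item an element $f_0$ such that the $3\times3$ matrix $\big(i(m_j,f_0m_k)\big)$ is invertible and has positive entries.
\end{enumerate}
Then there is $c>0$ such that the closure of $G\cdot m_1$ in $\PML(S)$ has Hausdorff dimension at least $h-2+c$, and for all large $L$ there are at least $L^{h-2+c}$ curves $x\in G\cdot m_1$ with $\|x\|\leq L$.
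\end{theorem}

\subsection{A train track}
Apply \S \ref{rauzysec} to $\Sigma$, for which
$$d=h-4.$$
Let $\nu^+,\nu^-$ be the attracting and repelling laminations of $\varphi$. After replacing $\tau_0$ by its image under a high power of the twist around $m_3$, and conjugating all loops accordingly, both $\nu^\pm$ are projectively close to $m_3$. So we may assume that
\begin{equation}\label{matrix}
\begin{pmatrix}
i(m_1,f_0m_1)&i(m_1,f_0m_2)&i(m_1,f_0\nu^+)\\
i(m_2,f_0m_1)&i(m_2,f_0m_2)&i(m_2,f_0\nu^+)\\
i(\nu^-,f_0m_1)&i(\nu^-,f_0m_2)&i(\nu^-,f_0\nu^+)
\end{pmatrix}
\end{equation}
is invertible and has positive entries.

Extend $\tau_0$ to a track $\tau$ on $S$ as follows. First add the curves $m_1,m_2$. Then, in each of the four punctured monogons of $\tau_0$, add a \emph{connector}: a branch that leaves the cusp and turns left onto the adjacent $m_j$. All complementary regions of $\tau$ are trigons.

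Let $W$ be the $h$-dimensional space of real weights on $\tau$ that satisfy the switch conditions, and let $V\subset W$ be the cone of nonnegative weights. Give $W$ the $\ell^1$ norm, and regard $V$ as a subset of $\ML(S)$. It contains $m_1,m_2$ and $V_0$. Thurston's form $\omega$ is a symplectic form on $W$, and is preserved by any mapping class that carries $\tau$ into itself \cite[\S 3.2]{PH}.

The two connectors at $m_j$ have the same weight $a_j$, which on $V$ is the intersection number with $m_j$. The two branches of $m_j$ have weights $t_j$ and $t_j+a_j$. The left Dehn twists $T_1,T_2$ around $m_1,m_2$ carry $\tau$ into itself, and for $k=(k_1,k_2)$ with $k_1,k_2\geq0$, the map $T^k:=T_1^{k_1}T_2^{k_2}$ acts on $W$ by
$$T^kx=x+k_1a_1(x)m_1+k_2a_2(x)m_2.$$
Since $T_j$ preserves $\omega$, the functional $a_j$ is a nonzero multiple of $\omega(m_j,\cdot)$.

When $\tau_0$ is split, we can drag each connector along with its cusp. In this way every loop $p$ becomes a mapping class of $S$, supported in $\Sigma$, that carries $\tau$ into itself. It acts on $W$, preserving $a_j$ and $t_j$ and commuting with $T^k$. We note two further properties.
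\begin{itemize}
\item The operator norm $\|p\|$ on $W$ is comparable to $\|B_p\|$. Indeed, a dragged connector runs alongside the boundary of a monogon of $p(\tau_0)$, and this boundary passes each branch at most twice.
\item If loops $p,p'$ diverge, then $p(V)$ and $p'(V)$ have disjoint interiors. Indeed, at the split where they diverge, the two cones satisfy opposite inequalities between the weights of the two competing branches, with or without connectors.
\end{itemize}

Let $\xi>1$ be the dilatation of $\varphi$. By Perron-Frobenius, $\xi^{-N}\varphi^N$ converges on $W$ to a positive multiple of a rank one map
$$\nu^+\otimes\ell:\ x\longmapsto \ell(x)\,\nu^+,$$
which we normalize to have norm one. Here, $\ell$ is positive on $V_0\setminus 0$. Since $i(\varphi x,\nu^-)=\xi\, i(x,\nu^-)$, the restriction of $\ell$ to $V$ is a positive multiple of $i(\cdot,\nu^-)$. Define linear maps
$$\alpha:=(a_1,a_2,\ell):W\longrightarrow\BR^3,\qquad \beta:\BR^3\longrightarrow W,$$
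where $\beta$ takes the standard basis to $m_1,m_2,\nu^+$.

\subsection{Returning from an excursion}

\begin{lemma}\label{return}
There is $f\in G$ that carries $\tau$ into itself, such that $f(V\setminus0)\subset\inte(V)$, and the matrix $\alpha f\beta$ is invertible with positive entries.
\end{lemma}

\begin{proof}
Let $\psi:=T_1T_2\varphi$. The tracks $\psi^n(\tau)$ all carry a lamination $\zeta$, which consists of $m_1,m_2,\nu^+$ and four leaves that run from the monogons of $\nu^+$ and spiral onto $m_1,m_2$. Each minimal component of $f_0(\zeta)$ crosses $m_1$, by \eqref{matrix}. So, $m_1\cup m_2$ cuts $f_0(\zeta)$ into compact arcs, which fall into finitely many isotopy classes.

The images of any essential arc of $\Sigma$ under powers of $\varphi$ converge to the union of $\nu^+$ and leaves running out of its punctured monogons. There can be no other leaves, as $\nu^+$ is maximal in $\Sigma$. So for large $n_1$, the images of our arcs under $\varphi^{n_1}$ are carried by $\tau_0$ and the connectors, up to twisting around $m_1,m_2$. For large $n_2$, it follows that the map $(T_1T_2)^{n_2}\varphi^{n_1}f_0$ takes $\zeta$ to a lamination carried by $\tau$.

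This map then takes a sufficiently thin train track neighborhood of $\zeta$ to a track carried by $\tau$. That neighborhood carries $\psi^{n_3}(\tau)$ for large $n_3$, since iterating $\psi$ unzips every cusp of $\tau$ arbitrarily far along $\zeta$. Hence
$$f_1:=(T_1T_2)^{n_2}\varphi^{n_1}f_0\,\psi^{n_3}$$
carries $\tau$ into itself.

As $n_3\to\infty$, the cone $\psi^{n_3}(V)$ converges to the cone spanned by $m_1,m_2,\nu^+$. So for large $n_3$, \eqref{matrix} implies that $a_1,a_2$ are positive on $f_1(V\setminus0)$. If $x\in V$ and $a_1(x),a_2(x)>0$, then all weights of $\psi(x)$ are positive. We can therefore set $f:=\psi f_1$. The factors on either side of $f_0$ only rescale $m_1,m_2,\nu^\pm$, so $\alpha f\beta$ is obtained from \eqref{matrix} by multiplying rows and columns by positive numbers.
\end{proof}

Fix such an $f$, and a closed cone $V'$ with
$$f(V\setminus0)\subset\inte(V'),\qquad V'\setminus0\subset\inte(V).$$

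\subsection{Long excursions}
The important point in the next lemma is that the sum in (1) is large, while the constants do not depend on $n$.

\begin{lemma}[Excursions]\label{excursions}
Given $\varepsilon>0$, there are $b\geq1$ and $\theta<1$, and for every large $n$ a finite set of loops $\CP_n$, such that the following hold with constants independent of $n$.
\begin{enumerate}
\item $2^n\lesssim\|p\|\leq e^{bn}$ for all $p\in\CP_n$, and $\sum_{p\in\CP_n}\|p\|^{-d}\gtrsim n$.
\item $p/\|p\|$ is within $\varepsilon$ of $\nu^+\otimes\ell$.
\item There is $\nu_p\in W$ within $\varepsilon$ of $\nu^+$ such that for all $x\in W$,
$$\dist(px,\BR\nu_p)\lesssim\theta^n\|p\|\,\|x\|.$$
\item For any fixed $K$, a nonzero point of $W$ lies in boundedly many of the cones $T^kp(V')$, where $p\in\CP_n$ and $0\leq k_1,k_2\leq K\|p\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a large $N$ that depends only on $\varepsilon$, let
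$$\CP_n:=\{\varphi^Nw\,\varphi^N : w\in\CW_l,\ n\leq l\leq2n\}.$$
Then (1) follows from Lemma \ref{words}, since each $l$ contributes a definite amount to the sum.

For (2), note that up to a constant factor,
$$\xi^{-2N}p=\ell(w\nu^+)\,\nu^+\otimes\ell+o(\|w\|)$$
as $N\to\infty$, uniformly in $w$. Since $\nu^+$ has positive weights on $\tau_0$, we have $\ell(w\nu^+)\asymp\|w\|$, and (2) follows.

For (3), write $p=p'p''$, cutting between two letters in the middle of $w$. Then $\|p'\|\,\|p''\|\asymp\|p\|$ and $\|p'\|\lesssim2^{-n/2}\|p\|$. The weights of $p''x$ outside $\tau_0$ are those of $x$. So up to an error $\lesssim\|p'\|\,\|x\|$, the vector $px$ is a linear combination of the columns of $B_{p'}$, with coefficients $\lesssim\|p''\|\,\|x\|$. The directions of these columns are exponentially close in $n$ to that of $p'\nu^+$. We take $\nu_p$ to be a multiple of $p'\nu^+$, which can be chosen close to $\nu^+$ since $p'$ begins with $\varphi^N$.

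For (4), suppose $x=T^kpy$ with $y\in V'\setminus0$. All weights of $y$ are comparable to $\|y\|$, so $a_1(x)\asymp\|y\|$ and $\|x\|\asymp\|p\|\,\|y\|$. Hence, $x$ determines $\|p\|$ up to a bounded factor. Also $x=p(T^ky)$ lies in the interior of $p(V)$, so no two of the possible loops $p$ diverge, and they form a chain under extension. Each ends with $\varphi$. So if the chain is long, its last member contains many more disjoint copies of $\varphi$ than its first, and has much larger norm. The chain therefore has bounded length. Finally,
$$t_j(x)/a_j(x)=k_j+t_j(y)/a_j(y)$$
determines $k_j$ up to a bounded error.
\end{proof}

\section{Slices}\label{slicesec}

We now prove Theorem \ref{lower}. We will choose a small $\eta$, then the $\varepsilon$ in Lemma \ref{excursions}, and lastly a large $n$. \emph{In this section, $C$ and all implied constants are independent of $n$.} Constants that may depend on $n$ are called $A$.

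\subsection{States and their children}
For a linear functional $P_j$ on $W$, define $P_j^\sharp\in W$ by $\omega(P_j^\sharp,\cdot)=P_j$. Call a linear map $P=(P_1,P_2,P_3):W\to\BR^3$ \emph{isotropic} if the space
$$\Theta_P:=\operatorname{span}(P_1^\sharp,P_2^\sharp,P_3^\sharp)$$
lies in $\ker P$. The map $\alpha$ is isotropic, since $a_j^\sharp$ is a multiple of $m_j$ and $\alpha(m_j)=0$. As $f$ is symplectic, $P^0:=\alpha f$ is isotropic too. Let
$$y^0:=P^0\beta(1,1,1),$$
a vector with positive entries.

A \emph{state} is a pair $(P,y)$, where $P$ is isotropic and within $\eta$ of $P^0$, and $y\in\BR^3$ is within $\eta$ of $y^0$ in each coordinate. Its \emph{slice} is the affine space $\Pi:=P^{-1}(y)$, of dimension $h-3$. The slice is foliated by translates of the $3$-dimensional space $\Theta_P$, which we call \emph{leaves}. If $\eta$ is small, the following hold uniformly over all states.
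\begin{itemize}
\item[(a)] The matrix $P\beta$ has bounded inverse, and the entries of $y$ and of $u:=(P\beta)^{-1}y$ are positive and $\asymp1$.
\item[(b)] All points of $\Pi\cap V$ have norm $\asymp1$, and $\Pi\cap V$ has volume $\asymp1$ in $\Pi$.
\item[(c)] The map $(a_1,a_2):\Theta_P\to\BR^2$ has a bounded right inverse.
\end{itemize}
Indeed, (a) follows from Lemma \ref{return}. For (b), the map $P^0$ is positive on $V\setminus0$. Also, $y^0$ lies in the interior of $P^0\beta(\BR^3_{\geq0})\subset P^0(V)$, so $(P^0)^{-1}(y^0)$ meets $\inte(V)$. For (c), note that $a_k(P_j^\sharp)$ is a fixed nonzero multiple of $P_j(m_k)$, and use (a).

Fix a state $(P,y)$. Given $p\in\CP_n$ and positive integers $k_1,k_2$, set
$$s:=\frac{u_3}{y^0_3\,\|p\|},\qquad \kappa:=(sk_1,\,sk_2,\,s\|p\|),\qquad y':=\diag(\kappa)^{-1}u.$$
Then $y_3'=y^0_3$. We say that $(p,k)$ is a \emph{child} of the state if $y'$ is within $\eta$ of $y^0$. For each $p$ there are $\asymp\|p\|^2$ such $k$, and they all satisfy $k_1,k_2\asymp\|p\|$. To a child we associate the maps
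$$\gamma:=T^kp\,f\in G,\qquad \hat\gamma:=s\gamma:W\longrightarrow W,$$
and we usually refer to the child itself as $\gamma$. Finally, set
$$Q:=P\beta\diag(\kappa),\qquad P':=Q^{-1}P\hat\gamma.$$
The matrices $Q$ and $Q^{-1}$ are bounded.

\begin{claim}\label{child}
If $\varepsilon$ is small, then $(P',y')$ is a state, and its slice $\Pi'$ satisfies $\hat\gamma(\Pi')=\Pi$ and $\hat\gamma(\Pi'\cap V)\subset\Pi\cap V$. Moreover:
\begin{enumerate}
\item $\hat\gamma:\Pi'\to\Pi$ has Lipschitz constant $\lesssim\theta^n$ and Jacobian $\asymp\|p\|^{-h}$.
\item $\hat\gamma$ takes leaves to leaves, and scales all distances in a leaf by a factor $\asymp\|p\|^{-2}$.
\end{enumerate}
\end{claim}

\begin{proof}
Since $p$ preserves $a_1,a_2$, we have
\begin{equation}\label{formula}
\hat\gamma=\big(\kappa_1\,m_1\otimes a_1+\kappa_2\,m_2\otimes a_2+\kappa_3\,p/\|p\|\big)f.
\end{equation}
By Lemma \ref{excursions} (2), this is $\beta\diag(\kappa)\alpha f+O(\varepsilon)$. Hence $P'=P^0+O(\varepsilon)$, with a constant that does not depend on $\varepsilon$. As $\gamma$ is symplectic, $P'$ is isotropic. So, $(P',y')$ is a state if $\varepsilon$ is small. Since $Q^{-1}y=y'$, we have $\hat\gamma(\Pi')=\Pi$, and the inclusion holds because $\gamma(V)\subset V$.

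Let $v\in\ker P'$. By \eqref{formula} and Lemma \ref{excursions} (3), the vector $\hat\gamma v$ is within $C\theta^n\|v\|$ of the span of $m_1,m_2,\nu_p$. If $\varepsilon$ is small, then $P$ is uniformly injective on this span, by (a). Since $P\hat\gamma v=0$, we get $\|\hat\gamma v\|\lesssim\theta^n\|v\|$. Next, $\hat\gamma$ has determinant $s^h$, and it induces the map $Q$ from $W/\ker P'$ to $W/\ker P$. So its Jacobian on slices is $\asymp s^h\asymp\|p\|^{-h}$.

For (2), apply $\sharp$ to the identity $QP'=sP\gamma$. As $\gamma$ is symplectic,
$$\sum_lQ_{jl}\,P_l'^\sharp=s\,\gamma^{-1}P_j^\sharp=s^2\,\hat\gamma^{-1}P_j^\sharp.$$
The bases $(P_j^\sharp)$ and $(P_l'^\sharp)$ are uniformly nondegenerate, and (2) follows.
\end{proof}

The \emph{piece} of a child is the set $\hat\gamma(\Pi'\cap V)\subset\Pi$. Let $r_0:=e^{-3bn}$.

\begin{claim}\label{packing}
For large $n$, the following hold in every leaf of every slice.
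\begin{enumerate}
\item A ball of radius at most $r_0$ in the leaf meets the pieces of boundedly many children.
\item The sum of $\|p\|^{-4}$, over all children whose pieces meet the leaf, is $\lesssim n$.
\end{enumerate}
\end{claim}

\begin{proof}
Suppose that $x$ lies in the leaf and in the piece of $\gamma$. Let $D_\gamma$ be the ball in the leaf with center $x$ and radius $c\|p\|^{-2}$, where $c>0$ is a small constant. By Claim \ref{child} (2), $\hat\gamma^{-1}(D_\gamma)$ lies within $Cc$ of a point of $\Pi'\cap V$. So if $c$ is small, $f$ maps it into a bounded subset of $V'$. Therefore,
$$D_\gamma\subset T^kp(V'),\qquad\text{and}\qquad 0\leq a_1,a_2\lesssim\|p\|^{-1}\ \text{ on }D_\gamma.$$
By Lemma \ref{excursions} (4), the balls $D_\gamma$ have bounded overlap. For large $n$ their radii exceed $r_0$, which gives (1).

For (2), consider the children with $\|p\|\in[t,2t]$. Their balls $D_\gamma$ have volume $\asymp t^{-6}$, and lie in a bounded part of the leaf on which $|a_1|,|a_2|\lesssim t^{-1}$. By (c), this part has volume $\lesssim t^{-2}$. So there are $\lesssim t^4$ such children, and they contribute a bounded amount to the sum. By Lemma \ref{excursions} (1), only $\lesssim n$ dyadic values of $t$ occur.
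\end{proof}

\subsection{A measure on each slice}
Give the children of a state the probabilities
$$\pi(\gamma):=\|p\|^{2-h}/Z,\qquad Z:=\sum_{\text{children}}\|p\|^{2-h}.$$
There are $\asymp\|p\|^2$ children for each $p$, and $d=h-4$. So by Lemma \ref{excursions} (1),
\begin{equation}\label{gain}
Z\asymp\sum_{p\in\CP_n}\|p\|^{-d}\gtrsim n.
\end{equation}
This is where we gain from allowing many scales.

Starting at any state, choose a random child $\gamma_1$, then a random child $\gamma_2$ of the new state, and so on. If $\Pi_j$ is the $j$th slice, the \emph{level $j$ pieces}
$$\hat\gamma_1\cdots\hat\gamma_j(\Pi_j\cap V)\subset\Pi$$
are nested. By Claim \ref{child} (1), their diameters are $\lesssim\theta^{nj/2}$ when $n$ is large. So they shrink to a random point of $\Pi$, whose distribution we call $\mu$.

This point lies in the cone over the closure of $G\cdot m_1$. Indeed, $f$ strictly contracts the Hilbert metric of $V$, and $T^kp$ does not expand it. So the cones $\gamma_1\cdots\gamma_j(V)$ shrink to a ray, and they contain the curves $\gamma_1\cdots\gamma_j(m_1)$.

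Let $\mu_j$ be the measure on $\Pi$ obtained by spreading the probability of each level $j$ piece uniformly over that piece, and let $\rho_j$ be its density. Define
$$F_j(r):=\sup_D\int_D\rho_j,\qquad 0<r\leq\infty,$$
where $D$ ranges over the balls of radius $r$ in all leaves of all slices, and the integral is with respect to $3$-dimensional volume. By (b), we have $F_0(r)\lesssim\min(r^3,1)$.

\begin{claim}\label{frostman}
There is $C$ such that for all large $n$,
$$F_j(r)\leq A\,C^j\,n^{-i}\,r^2$$
whenever $0\leq i\leq j$, and either $i=0$ or $r\leq r_0^{\,i}$.
\end{claim}

\begin{proof}
The measure $\mu_{j+1}$ is the sum over children $\gamma$ of $\pi(\gamma)$ times the image under $\hat\gamma$ of the measure $\mu_j$ on $\Pi'$. Let $D$ be a ball of radius $r$ in a leaf. By Claim \ref{child} and \eqref{gain}, the contribution of $\gamma$ to $\int_D\rho_{j+1}$ is at most a constant times
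$$\frac{\|p\|^{2-h}}{n}\cdot\|p\|^{h}\cdot\|p\|^{-6}\cdot F_j(C\|p\|^2r)\ =\ \frac{\|p\|^{-4}}{n}\,F_j(C\|p\|^2r).$$
The first three factors come from the probability, the Jacobian on slices, and the Jacobian on leaves. The contribution vanishes unless the piece of $\gamma$ meets $D$.

Taking $r=\infty$, Claim \ref{packing} (2) gives $F_{j+1}(\infty)\leq CF_j(\infty)$. Hence,
\begin{equation}\label{large}
F_j(r)\leq A\,C^jr^2\qquad\text{for } r> r_0.
\end{equation}
If instead $r\leq r_0$, then by Claim \ref{packing} (1) only boundedly many children contribute. For large $n$ we have $C\|p\|^2\leq1/r_0$, so
\begin{equation}\label{small}
\frac{F_{j+1}(r)}{r^2}\leq\frac Cn\ \sup_{r'\leq r/r_0}\frac{F_j(r')}{(r')^2}\qquad\text{for } r\leq r_0.
\end{equation}
The claim is true for $j=0$. It follows for all $j$ by induction, using \eqref{large} when $r>r_0$ and \eqref{small} otherwise.
\end{proof}

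\subsection{The proof of Theorem \ref{lower}}
We first bound the dimension. Given a small $r>0$, set
$$i:=\Big\lfloor\frac{\log(1/r)}{3bn}\Big\rfloor,\qquad j:=\Big\lceil\frac{b'\log(1/r)}{n}\Big\rceil,$$
where $b':=\max\big(2,\,4/\log(1/\theta)\big)$. Then $i\leq j$ and $r\leq r_0^{\,i}$, and all level $j$ pieces have diameter at most $r/2$. For any $x\in\Pi$, Fubini's theorem and Claim \ref{frostman} give
$$\mu\big(B(x,r/2)\big)\leq\mu_j\big(B(x,r)\big)\lesssim r^{h-6}F_j(r)\leq A\,r^{h-4+c},$$
where
$$c:=\frac1n\Big(\frac{\log n}{3b}-b'\log C\Big).$$
Since $b,b',C$ do not depend on $n$, we have $c>0$ for large $n$.

Let $E\subset V$ be the set of points in the cone over the closure of $G\cdot m_1$. By the mass distribution principle, $E\cap(P^0)^{-1}(y)$ has dimension at least $h-4+c$ for \emph{every} $y$ in an open subset of $\BR^3$. The slicing inequality \cite[Theorem 7.7]{Mattila} then implies that $\dim_HE\geq h-1+c$. Projectivizing lowers the dimension by one, giving the first assertion.

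\medskip

For the count, fix a large $L$. Run the random sequence of children until the first time $i$ at which $\|p_1\|\cdots\|p_i\|\geq L$. By Lemma \ref{excursions} (1),
$$\frac{\log L}{bn}\leq i\leq1+\frac{b'\log L}{n}.$$
Some value of $i$ occurs with probability at least $2^{-i}$. By \eqref{gain}, each stopped sequence of that length has probability at most $(C/n)^iL^{2-h}$, so there are at least $(n/2C)^iL^{h-2}$ of them.

Each of these sequences gives a curve $\gamma_1\cdots\gamma_i(m_1)\in G\cdot m_1$, of length at most $C^ie^{bn}L$. Since $f(V)\subset V'$, applying Lemma \ref{excursions} (4) repeatedly shows that a given curve arises from at most $C^i$ of the sequences. After enlarging $C$, we have found at least
$$L^{h-2+\log(n/C)/(bn)}\quad\text{curves of length at most}\quad A\,L^{1+(b'\log C)/n}.$$
For large $n$, the ratio of the two exponents is strictly greater than $h-2$. As $L$ was arbitrary, this gives the second assertion, after decreasing $c$. \qed

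\section{Back to meridians}\label{meridiansec}

It remains to find a suitable group $G$. Choose disjoint meridians $m_1,m_2$ with connected complement, and let $m_3$ be a band sum of the two, so that the three curves bound a pair of pants. Any two of them have connected complement, and any two have the same normal closure $\mathcal K$ in $\pi_1S$. Let $G$ be the group of mapping classes that preserve $\mathcal K$. It contains every mapping class that fixes two of the three curves.

Since $\mathcal K$ dies in $\pi_1H$, all curves in $G\cdot m_1$ are meridians, although for $g\geq3$ most elements of $G$ do not extend over $H$.

\begin{lemma}\label{nondegenerate}
There is $f_0\in G$ such that $\big(i(m_j,f_0m_k)\big)$ is invertible and has positive entries.
\end{lemma}

\begin{proof}
We replace the three curves one at a time,
$$(m_1,m_2,m_3)\longrightarrow(x_1,m_2,m_3)\longrightarrow(x_1,x_2,m_3)\longrightarrow(x_1,x_2,x_3),$$
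each time applying a high power of a pseudo-Anosov map on the complement of the two curves that are kept. Inductively, any two curves in each triple normally generate $\mathcal K$, so all these maps lie in $G$.

For high enough powers, $x_1$ crosses $m_1$ and $x_2$ crosses $m_2$. Then each $m_j$ meets the complement of $x_1\cup x_2$ essentially, so we can arrange that $x_3$ crosses all three $m_j$. The matrix $J:=\big(i(m_j,x_l)\big)$ is then upper triangular, with positive diagonal and positive last column.

Let $f_0$ be the product of the left twists around $x_1,x_2,x_3$. It fixes $x_1,x_2$, so it lies in $G$. Since $i(m_j,m_k)=0$, the twist inequality \cite[Proposition 3.4]{FM} gives
$$i(m_j,f_0m_k)=\sum_li(m_j,x_l)\,i(x_l,m_k).$$
This is the matrix $JJ^t$, which is invertible and has positive entries.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{main} and \ref{count}]
The upper bounds are Theorem \ref{upper}. By Lemma \ref{nondegenerate}, Theorem \ref{lower} applies to $G$. This gives the lower bounds, since $G\cdot m_1$ consists of meridians.
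\end{proof}

\begin{proof}[Proof of Corollary \ref{filling}]
A measured lamination that is not minimal and filling has zero intersection number with some simple closed curve. For each curve, such laminations form a polyhedron of dimension $h-2$ in $\PML(S)$. So, the laminations that are not minimal and filling have Hausdorff dimension $h-2<\dim_H\Lambda$, and the minimal filling laminations in $\Lambda$ have the same dimension as $\Lambda$. This number is not an integer, while the dimension of a countable union of Lipschitz submanifolds is.
\end{proof}

\begin{remark}\label{general}
Let $M$ be any compact, orientable, irreducible $3$-manifold, and let $S\subset\partial M$ be a component of genus $g\geq2$. The meridians of $M$ on $S$ are the meridians of a compression body, see \cite[\S 2.4]{BL}, and filling in its interior boundary makes them meridians of a handlebody. So the upper bounds hold for $M$. The lower bounds hold, with the same proof, as soon as $S$ contains two disjoint meridians whose union is nonseparating.
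\end{remark}

\begin{thebibliography}{99}

\bibitem{ACT} G. Arzhantseva, C. Cashen and J. Tao, \emph{Growth tight actions}, Pacific J. Math. \textbf{278} (2015).

\bibitem{Athreya} J. Athreya, \emph{Quantitative recurrence and large deviations for Teichm\"uller geodesic flow}, Geom. Dedicata \textbf{119} (2006).

\bibitem{ABEM} J. Athreya, A. Bufetov, A. Eskin and M. Mirzakhani, \emph{Lattice point asymptotics and volume growth on Teichm\"uller space}, Duke Math. J. \textbf{161} (2012).

\bibitem{AHS} A. Avila, P. Hubert and A. Skripchenko, \emph{On the Hausdorff dimension of the Rauzy gasket}, Bull. Soc. Math. France \textbf{144} (2016).

\bibitem{AR} A. Avila and M. J. Resende, \emph{Exponential mixing for the Teichm\"uller flow in the space of quadratic differentials}, Comment. Math. Helv. \textbf{87} (2012).

\bibitem{Beardon} A. Beardon, \emph{The exponent of convergence of Poincar\'e series}, Proc. London Math. Soc. \textbf{18} (1968).

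\bibitem{BJM} I. Biringer, J. Johnson and Y. Minsky, \emph{Extending pseudo-Anosov maps into compression bodies}, J. Topol. \textbf{6} (2013).

\bibitem{BL} I. Biringer and C. Lecuire, \emph{Homoclinic leaves, Hausdorff limits, and homeomorphisms}, arXiv:2310.18412.

\bibitem{BoL} C. Boissy and E. Lanneau, \emph{Dynamics and geometry of the Rauzy-Veech induction for quadratic differentials}, Ergodic Theory Dynam. Systems \textbf{29} (2009).

\bibitem{BD} C. Bonatti and L. D\'iaz, \emph{Persistent nonhyperbolic transitive diffeomorphisms}, Ann. of Math. \textbf{143} (1996).

\bibitem{Bowditch} B. Bowditch, \emph{Intersection numbers and the hyperbolicity of the curve complex}, J. Reine Angew. Math. \textbf{598} (2006).

\bibitem{EMR} A. Eskin, M. Mirzakhani and K. Rafi, \emph{Counting closed geodesics in strata}, Invent. Math. \textbf{215} (2019).

\bibitem{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.

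\bibitem{GadreLimit} V. Gadre, \emph{The limit set of the handlebody set has measure zero}, arXiv:1105.2980.

\bibitem{GadreNC} V. Gadre, \emph{Dynamics of non-classical interval exchanges}, Ergodic Theory Dynam. Systems \textbf{32} (2012).

\bibitem{Kerckhoff} S. Kerckhoff, \emph{The measure of the limit set of the handlebody group}, Topology \textbf{29} (1990).

\bibitem{Lecuire} C. Lecuire, \emph{An extension of the Masur domain}, in Spaces of Kleinian groups, Cambridge Univ. Press, 2006.

\bibitem{LS} F. Luo and R. Stong, \emph{Dehn-Thurston coordinates for curves on surfaces}, Comm. Anal. Geom. \textbf{12} (2004).

\bibitem{MS} J. Maher and S. Schleimer, \emph{The compression body graph has infinite diameter}, Algebr. Geom. Topol. \textbf{21} (2021).

\bibitem{Masur} H. Masur, \emph{Measured foliations and handlebodies}, Ergodic Theory Dynam. Systems \textbf{6} (1986).

\bibitem{MM1} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. \textbf{138} (1999).

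\bibitem{MM2} H. Masur and Y. Minsky, \emph{Quasiconvexity in the curve complex}, Contemp. Math. \textbf{355} (2004).

\bibitem{Mattila} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge Univ. Press, 1995.

\bibitem{Mirzakhani} M. Mirzakhani, \emph{Growth of the number of simple closed geodesics on hyperbolic surfaces}, Ann. of Math. \textbf{168} (2008).

\bibitem{PH} R. Penner and J. Harer, \emph{Combinatorics of train tracks}, Princeton Univ. Press, 1992.

\bibitem{Yang} W. Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. (2019), no.~23.

\end{thebibliography}

\end{document}
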